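\documentclass[12pt,a4paper]{amsart}
\usepackage[marginratio=1:1]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\C}{{\mathfrak C}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\dt}{\mathrm{def},\mathrm{top}}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\autf}{Autf}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fct}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\title{Extension bases, definable groups, and G-compactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

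\begin{document}

\begin{abstract}
We prove that an arbitrary first order theory is G-compact over every extension base for forking. More precisely, Lascar strong types over an extension base have diameter at most $2$, and this bound is optimal. G-compactness was previously known under the stronger assumption of amenability, or under additional tameness assumptions such as $\mathrm{NTP}_2$ or $\mathrm{NSOP}_1$.

For a group $G$ definable in a model $M$, we show that ${G^*}^{00}_M={G^*}^{000}_M$ unless $G^*$ is covered by finitely many definable sets, each with infinitely many pairwise disjoint left translates. We also obtain a version for groups topologized by definable subgroups. Both results come from a stabilizer theorem which holds for any proper left-invariant ideal, with no measure and no S1 assumption. Its proof uses topological dynamics.
\end{abstract}

\maketitle

\setcounter{section}{-1}
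\section{Introduction}

A complete theory $T$ is \emph{G-compact over} a parameter set $B$ if Lascar strong types over $B$ coincide with Kim-Pillay strong types over $B$, for tuples of any small length. Equivalently, the Lascar Galois group over $B$ is Hausdorff. For $B=\emptyset$ one says simply that $T$ is G-compact. For a group $G$ definable in a model $M$, the analogous property is the equality of the connected components ${G^*}^{00}_M$ and ${G^*}^{000}_M$. Not all theories are G-compact \cite{CLPZ}, and the general sufficient conditions relevant here are of two kinds.

The first kind is dynamical. Krupi\'nski and Pillay \cite[Theorem 0.7]{KP} proved that $\Th(M)$ is G-compact whenever $M$ is a countable, $\omega$-categorical structure with amenable automorphism group. Hrushovski, Krupi\'nski and Pillay \cite{HKP2} extended this to all \emph{amenable theories}, that is, theories in which each type over $\emptyset$ extends to an automorphism-invariant global Keisler measure. The proofs in both papers use the measure in an essential way.

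The second kind comes from classification theory. A set $B$ is an \emph{extension base} if no type over $B$ forks over $B$. In a simple theory every set is an extension base, and G-compactness holds over every set \cite{Ki}. G-compactness over extension bases was proved for NIP theories by Hrushovski and Pillay \cite{HP}, and for $\mathrm{NTP}_2$ theories by Ben Yaacov and Chernikov \cite{BC}. Dobrowolski, Kim and Ramsey \cite[Corollary 5.9]{DKR} proved it for $\mathrm{NSOP}_1$ theories in which all sets are extension bases. These proofs rely on the good behavior of independence in the respective classes.

Several of these results bound the diameters of Lascar strong types. Write $d_B(a,b)\leq n$ if $a$ can be joined to $b$ in $n$ steps, each step being a pair which starts a $B$-indiscernible sequence. Define $d'_B$ in the same way, with steps given by pairs having the same type over some model containing $B$. Then $d'_B\leq d_B\leq 2d'_B$. For $\mathrm{NTP}_2$ theories, the bound $d_B\leq 3$ from \cite{BC} was improved to $d_B\leq 2$ by Simon \cite{Si}. For amenable theories, \cite{HKP2} gives $d'_\emptyset\leq 4$, and $d'_\emptyset\leq 2$ when the measures are definable.

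In an amenable theory $\emptyset$ is an extension base. So all the above results take place over an extension base. Our main result says that this assumption alone is enough.

\begin{thm}\label{thm: main}
Let $T$ be any complete theory and $B$ an extension base. Suppose that the (possibly infinite) tuples $a$ and $b$ have the same Lascar strong type over $B$. Then there is $c$ such that $\tp(c/Bab)$ does not fork over $B$ and each of the pairs $(a,c)$ and $(b,c)$ starts a $B$-indiscernible sequence. In particular, $d_B(a,b)\leq 2$, and $T$ is G-compact over $B$.
\end{thm}

The hypothesis is strictly weaker than amenability, since there are non-amenable simple theories \cite{CHK}. In the amenable case, the theorem lowers the bound from \cite{HKP2} to the best possible one.

\begin{cor}\label{cor: amenable}
Let $T$ be amenable, for example the theory of a countable, $\omega$-categorical structure with amenable automorphism group. Then Lascar strong types over $\emptyset$ have diameter at most $2$ with respect to both $d_\emptyset$ and $d'_\emptyset$. For amenable theories neither bound can be improved.
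\end{cor}

We turn to groups. Let $G$ be a topological group definable in $M$, with a basis of neighborhoods of the identity consisting of definable open subgroups. The discrete topology is allowed. By \cite[Theorem 0.5]{KP}, definable topological amenability of $G$ implies that the components ${G^*}^{00}_{\dt}$ and ${G^*}^{000}_{\dt}$ (recalled in Section \ref{section: groups}) coincide. We replace the measure by a covering condition.

Call a subgroup of $G^*$ \emph{basic} if it is a finite intersection of $G^*$-conjugates of groups of the form $H^*$, with $H$ a definable open subgroup of $G$. Call a set $D\subseteq G^*$, definable with parameters from the monster model, \emph{sparse} if $LD=D$ for some basic $L$ and there are $g_i\in G^*$, $i<\omega$, such that the sets $g_iD$ are pairwise disjoint. When $G$ is discrete, the condition involving $L$ is vacuous.

\begin{thm}\label{thm: groups}
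Let $G$ be as above, and assume that $G^*$ is not a finite union of sparse sets. Then ${G^*}^{00}_{\dt}={G^*}^{000}_{\dt}$. For discrete $G$ this says that ${G^*}^{00}_M={G^*}^{000}_M$.
\end{thm}

This covers all definably topologically amenable groups of the above kind. In the discrete case it also covers groups with a global type whose orbit is bounded, which need not be definably amenable by a recent example of Chernikov \cite{Ch}. For groups with suitable f-generic types, the equality of the components was known under NIP \cite{HP} and under $\mathrm{NTP}_2$ \cite{MOS}.

Both theorems follow from one statement about a topological group $\Gamma$, which we do not assume to be Hausdorff. Let $\cA(\Gamma)$ be the Boolean algebra of all $A\subseteq\Gamma$ such that $\Lambda A\Lambda=A$ for some open subgroup $\Lambda$. It is closed under left and right translations. A subset $\Theta$ of a group is \emph{thick} if for every sequence $(g_i)_{i<\omega}$ in the group there are $i<j$ with $g_i^{-1}g_j\in\Theta$.

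\begin{thm}\label{thm: stabilizer}
Let $\cI$ be a proper ideal of $\cA(\Gamma)$ invariant under left translations, and call the members of $\cA(\Gamma)\setminus\cI$ \emph{wide}. For every thick $\Theta\in\cA(\Gamma)$ and every $k\geq 1$ there are wide sets $A_1,\dots,A_n$ such that
$$\Theta\cap\sigma\Theta \text{ is wide for all } \sigma\in\left(A_1A_1^{-1}\cap\dots\cap A_nA_n^{-1}\right)^k.$$
\end{thm}

The closest earlier results are the stabilizer theorems of Hrushovski \cite{Hr} and Montenegro, Onshuus and Simon \cite{MOS}, which require the ideal to be S1, and that of Massicot and Wagner \cite{MW}, which follows Sanders \cite{Sa} and requires a measure. The S1 property for the forking ideal is the chain condition, which is a main ingredient of \cite{BC} and fails in general. Without it, the intersection of two translates of a wide set may be non-empty but not wide, so the usual iteration stops after one step.

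We iterate in the Ellis group instead. We define \emph{mixing} subsets of this group and show that a mixing set can be enlarged using just one non-empty intersection of two translates of a wide set (Lemma \ref{lem: key}). This is done in Section \ref{section: dynamics}. Theorems \ref{thm: groups} and \ref{thm: main} are deduced in Sections \ref{section: groups} and \ref{section: main}, respectively.

The application of Ellis groups to connected components and strong types goes back to \cite{Ne,KP17,KPR}. Mixing sets are a variant of the higher order regionally proximal relations of topological dynamics (see \cite{Au2}). The inductive construction in Lemma \ref{lem: thick} is similar in spirit to the one used by Host and Kra \cite{HK} for subsets of the integers.

\section{A few preliminaries}

We work in a monster model $\C$ of a complete theory. Parameter sets, models and tuples are small. If $G$ is definable in $M\prec\C$, then $G^*$ stands for $G(\C)$. Definable sets are identified with formulas defining them.

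Let a group $\Gamma$ act by homeomorphisms on a compact Hausdorff space $\Omega$. The \emph{Ellis semigroup} $E$ is the closure in $\Omega^\Omega$ of the set of maps given by the elements of $\Gamma$, with composition as the operation. It is compact. Right multiplication by any element of $E$ is continuous, and so is left multiplication by any element of $\Gamma$. The following is standard; see \cite[Chapter I]{Gl} or \cite[Chapters 3 and 6]{Au}.

\begin{fct}\label{fct: Ellis}
$E$ has a minimal left ideal $X$, and any such $X$ has the following properties.\\
i) $X$ is closed and every $\Gamma$-orbit in $X$ is dense. So finitely many translates of any non-empty open subset of $X$ cover $X$.\\
ii) $X$ contains an idempotent $u$. For any such $u$ we have $xu=x$ for all $x\in X$, and $K:=uX$ is a group with identity $u$ (the \emph{Ellis group}).
\end{fct}

We will use two consequences without further mention. First, $K$ acts on $X$ on the right by the homeomorphisms $x\mapsto x\alpha$, which commute with the left action of $E$. Second, a closed subset of $X\times X$ or of $\Omega\times X$ which is invariant under the diagonal action of $\Gamma$ is invariant under the diagonal action of $E$.

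\section{A stabilizer theorem via topological dynamics}\label{section: dynamics}

This section is devoted to the proof of Theorem \ref{thm: stabilizer}. Fix $\Gamma$ and $\cI$ as in its statement, and put $\cA=\cA(\Gamma)$.

\subsection{The setting}

Let $\Omega$ be the Stone space of $\cA$, with the action $gq=\{gA:A\in q\}$. Take $E,X,u,K$ for this action as in Fact \ref{fct: Ellis}. The ultrafilters consisting of wide sets form a non-empty, closed, $\Gamma$-invariant set $Y\subseteq\Omega$, so $EY\subseteq Y$. Fix $p\in Y$. Replacing $p$ by $up$, we assume that $up=p$.

For clopen $W,V\subseteq X$ put
$$N(W,V)=\{g\in\Gamma: gW\cap V\neq\emptyset\}.$$
Every clopen subset of $X$ is a finite Boolean combination of sets $\{x\in X:A\in xq\}$, where $A\in\cA$ and $q\in\Omega$. So it is stabilized by an open subgroup of $\Gamma$. Therefore, $N(W,V)\in\cA$. For $g,h\in\Gamma$ and $\alpha\in K$ we have
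\begin{equation}\label{eq: N}
N(gW,hV)=hN(W,V)g^{-1}\quad\text{and}\quad N(W\alpha,V\alpha)=N(W,V).
\end{equation}

Let $\cJ$ be the family of finite intersections of sets $AA^{-1}$ with $A$ wide. It is downward directed and closed under conjugation, and its members are symmetric and contain the identity. Hence,
$$Q:=\bigcap_{J\in\cJ}\overline{\{(x,fx):x\in X,\ f\in J\}}$$
is a closed, reflexive, $\Gamma$-invariant relation on $X$. Put
$$\Delta=\{\beta\in K:(u,\beta)\in Q\},$$
and note that $u\in\Delta$.

\begin{rem}\label{rem: Delta}
i) If $(x,x')\in Q$ and $\eta\in uE$, then $\eta x,\eta x'\in K$ and $\eta x'\in(\eta x)\Delta$.\\
ii) Let $\beta\in\Delta$, let $A$ be wide, and let $O\subseteq X$ be non-empty and open. Then there is $f\in\Gamma$ such that $A\cap fA\neq\emptyset$ and $O\cap fO\beta\neq\emptyset$.
\end{rem}

\begin{proof}
i) Both points lie in $uEX\subseteq K$. Applying $(\eta x)^{-1}\eta\in E$ to the pair $(x,x')$, we get $(u,(\eta x)^{-1}\eta x')\in Q$.

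ii) For $x\in O$ we have $(x,x\beta)=(xu,x\beta)\in Q\cap(O\times O\beta)$. So there are $x'\in O$ and $f'\in AA^{-1}$ with $f'x'\in O\beta$. Take $f=f'^{-1}$.
\end{proof}

\subsection{Mixing subsets of the Ellis group}

\begin{dfn}
A set $\Phi\subseteq K$ is \emph{mixing} if for all non-empty clopen $W,V\subseteq X$ the family $\{N(W,V\alpha):\alpha\in\Phi\}$ has the finite intersection property.
\end{dfn}

Singletons are mixing by Fact \ref{fct: Ellis}(i). A set is mixing if and only if all its finite subsets are.

\begin{lem}\label{lem: pigeonhole}
Let $\Phi$ be a non-empty, finite mixing set, $V\subseteq X$ a non-empty clopen set, and $\chi$ an arbitrary coloring of $\Gamma$ with finitely many colors. Then there are $g_\alpha\in\Gamma$, $\alpha\in\Phi$, all of the same color, such that $\bigcap_{\alpha\in\Phi}g_\alpha V\alpha\neq\emptyset$.
\end{lem}

\begin{proof}
Write $\Phi=\{\alpha_1,\dots,\alpha_n\}$. We construct non-empty clopen sets $X=O_0\supseteq O_1\supseteq\dots$ and elements $h_1,h_2,\dots$ of $\Gamma$. Given $O_{i-1}$, choose $h_i$ with $h_i^{-1}\in\bigcap_{\alpha\in\Phi}N(O_{i-1},V\alpha)$. Then $O_{i-1}$ meets $h_iV\alpha$ for every $\alpha\in\Phi$. Let $l$ be the number of $j\leq i$ with $\chi(h_j)=\chi(h_i)$, and put
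$$O_i=O_{i-1}\cap h_iV\alpha_l.$$
We stop when $l=n$ for the first time, which must happen as there are finitely many colors. Let $i_1<\dots<i_n$ be the steps at which the last color appeared, and put $g_{\alpha_l}=h_{i_l}$. Then $\emptyset\neq O_{i_n}\subseteq\bigcap_{l\leq n}g_{\alpha_l}V\alpha_l$.
\end{proof}

The next lemma is the main step of the proof.

\begin{lem}\label{lem: key}
Let $\Phi$ be a non-empty, finite mixing set, let $\beta\in\Delta$, and put $\Psi=\Phi\cup\Phi\beta$. For every finite clopen cover $\cW$ of $X$ and every non-empty clopen $V\subseteq X$ there are $W\in\cW$ and $q\in\Gamma p$ such that $N(W,V\gamma)\in q$ for all $\gamma\in\Psi$. In particular, $\Psi$ is mixing.
\end{lem}

\begin{proof}
Consider the finite subalgebra of $\cA$ generated by the sets $N(W,V\gamma)$ for $W\in\cW$ and $\gamma\in\Psi$. For $g\in\Gamma$, let $\chi(g)$ be the unique atom of this subalgebra which belongs to $g^{-1}p$. By Lemma \ref{lem: pigeonhole}, there are an atom $A$ and elements $g_\alpha$, $\alpha\in\Phi$, such that $g_\alpha A\in p$ for all $\alpha\in\Phi$ and
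$$O:=\bigcap_{\alpha\in\Phi}g_\alpha V\alpha\neq\emptyset.$$
The set $A':=\bigcap_{\alpha\in\Phi}g_\alpha A$ belongs to $p$, so it is wide. Remark \ref{rem: Delta}(ii) gives $f\in\Gamma$ together with
$$h\in A'\cap fA'\quad\text{and}\quad r\in O\cap fO\beta.$$
Choose $W\in\cW$ containing $h^{-1}r$. For each $\alpha\in\Phi$:
\begin{itemize}
\item $g_\alpha^{-1}h$ belongs to $A$ and sends $h^{-1}r$ to $g_\alpha^{-1}r\in V\alpha$;
\item $g_\alpha^{-1}f^{-1}h$ belongs to $A$ and sends $h^{-1}r$ to $g_\alpha^{-1}f^{-1}r\in V\alpha\beta$.
\end{itemize}
Thus, $A$ meets $N(W,V\gamma)$ for every $\gamma\in\Psi$. Being an atom, $A$ is contained in all these sets. So $q=g_\alpha^{-1}p$ works, for any $\alpha\in\Phi$.

For the last assertion, take any non-empty clopen $W_0$, and let $\cW$ be a finite cover by translates of $W_0$. We get $g\in\Gamma$ with $\bigcap_{\gamma\in\Psi}N(gW_0,V\gamma)\neq\emptyset$. By \eqref{eq: N}, $\bigcap_{\gamma\in\Psi}N(W_0,V\gamma)\neq\emptyset$.
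\end{proof}

\begin{cor}\label{cor: maximal}
There is a maximal mixing set $\Phi\ni u$, and it satisfies $\Phi\Delta\subseteq\Phi$.
\end{cor}

\begin{proof}
It exists by Zorn's lemma. For $\beta\in\Delta$, all finite subsets of $\Phi\cup\Phi\beta$ are mixing by Lemma \ref{lem: key}. So $\Phi\beta\subseteq\Phi$ by maximality.
\end{proof}

\subsection{Mixing sets and thick sets}

For $w\in X$ define
\begin{align*}
R_w&=\{(q,x)\in\Omega\times X: N(W,V)\in q\text{ for all clopen }W\ni w\text{ and }V\ni x\},\\
S(w)&=\{\alpha\in K:(p,\alpha)\in R_w\}.
\end{align*}

\begin{lem}\label{lem: S}
i) If $(q,x)\in R_w$ and $\eta\in E$, then $(\eta q,\eta x)\in R_w$.\\
ii) $S(w\beta)=S(w)\beta$ for all $\beta\in K$.\\
iii) There is $\eta\in uE$ such that $\eta w\in S(w)$ for all $w\in X$.\\
iv) $\delta S(w)$ is mixing for all $\delta\in K$.
\end{lem}

\begin{proof}
i) $R_w$ is closed by its definition, and $\Gamma$-invariant by \eqref{eq: N}.

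ii) This follows from the second equality in \eqref{eq: N}.

iii) Let $q_1\in\Omega$ be the principal ultrafilter at the identity of $\Gamma$. Clearly, $(q_1,w)\in R_w$ for all $w$. The orbit of $q_1$ is dense in $\Omega$, so $\eta q_1=p$ for some $\eta\in E$. Since $up=p$, we can replace $\eta$ by $u\eta$. Then $\eta w\in K$, and $(p,\eta w)\in R_w$ by (i).

iv) Given non-empty clopen $W$ and $V$, choose $g,h\in\Gamma$ with $w\in gW$ and $u\in hV\delta$. For every $\alpha\in S(w)$ we have $\alpha\in hV\delta\alpha$, so
$$hN(W,V\delta\alpha)g^{-1}=N(gW,hV\delta\alpha)\in p.$$
This gives the finite intersection property.
\end{proof}

\begin{prop}\label{prop: w}
There is $w\in X$ such that $S(w)\Delta\subseteq S(w)$.
\end{prop}

\begin{proof}
Let $\Phi$ be as in Corollary \ref{cor: maximal}. The set $Xp\subseteq\Omega$ is compact and contains $\Gamma p=\Gamma up$. We claim that there is $(w,q)\in X\times Xp$ such that $(q,\alpha)\in R_w$ for all $\alpha\in\Phi$.

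Suppose not. The clopen neighborhoods of $\alpha\in K$ are exactly the sets $V\alpha$ with $V$ a clopen neighborhood of $u$. So for every $(w,q)\in X\times Xp$ there are $\alpha\in\Phi$ and clopen sets $W\ni w$ and $V\ni u$ with $N(W,V\alpha)\notin q$. By compactness, there are finitely many triples $(W_i,V_i,\alpha_i)$, with $u\in V_i$ and $\alpha_i\in\Phi$, such that the clopen sets
$$W_i\times\{q\in\Omega:N(W_i,V_i\alpha_i)\notin q\}$$
cover $X\times Xp$. Put $V=\bigcap_iV_i$, and let $\cW$ be the partition of $X$ into the atoms of the algebra generated by the $W_i$. Lemma \ref{lem: key}, applied to the set of the $\alpha_i$ and to $\beta=u$, gives $W\in\cW$ and $q\in\Gamma p$ with $N(W,V\alpha_i)\in q$ for all $i$. Pick $w\in W$, and then $i$ such that $w\in W_i$ and $N(W_i,V_i\alpha_i)\notin q$. Then $W\subseteq W_i$, so $N(W,V\alpha_i)\subseteq N(W_i,V_i\alpha_i)$, a contradiction.

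Take $(w,q)$ as claimed, write $q=xp$ with $x\in X$, and put $\delta=ux\in K$. Then $\delta^{-1}q=\delta^{-1}uxp=up=p$. By Lemma \ref{lem: S}(i), $\delta^{-1}\Phi\subseteq S(w)$, that is, $\Phi\subseteq\delta S(w)$. By Lemma \ref{lem: S}(iv) and the maximality of $\Phi$, equality holds. Hence, $S(w)\Delta=\delta^{-1}\Phi\Delta\subseteq S(w)$.
\end{proof}

\begin{lem}\label{lem: thick}
If $w\in X$, $\alpha\in S(w)$, and $\Theta\in\cA$ is thick, then $\Theta\in w\alpha^{-1}p$.
\end{lem}

\begin{proof}
By Lemma \ref{lem: S}(ii), we can replace $w$ by $w\alpha^{-1}$ and assume that $\alpha=u$. Then $(p,u)\in R_w$, so $(xp,x)\in R_w$ for all $x\in X$ by Lemma \ref{lem: S}(i).

The set $U=\{x\in X:\Theta\notin xp\}$ is clopen, and $gU=\{x\in X:g\Theta\notin xp\}$ for $g\in\Gamma$. Suppose for a contradiction that $w\in U$. We construct $g_0,g_1,\ldots\in\Gamma$ so that $g_j\notin g_i\Theta$ for $i<j$, and so that each set $V_n:=\bigcap_{i<n}g_iU$ is non-empty (where $V_0=X$).

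Given $g_0,\dots,g_{n-1}$, pick $x\in V_n$. The ultrafilter $xp$ contains $\Gamma\setminus g_i\Theta$ for all $i<n$. It also contains $N(U,V_n)$, because $(xp,x)\in R_w$. Choose $g_n$ in the intersection of these sets. Then $V_{n+1}=V_n\cap g_nU\neq\emptyset$, and the construction continues. The resulting sequence contradicts the thickness of $\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: stabilizer}]
Suppose that the conclusion fails. Then for each $J\in\cJ$ there are $f^J_1,\dots,f^J_k\in J$ such that $\Theta\cap\sigma_J\Theta\in\cI$, where $\sigma_J=f^J_k\cdots f^J_1$. Take $w$ from Proposition \ref{prop: w}, and consider the net
$$\left(w,\ f_1^Jw,\ f_2^Jf_1^Jw,\ \dots,\ \sigma_Jw\right)_{J\in\cJ}$$
in $X^{k+1}$, with $\cJ$ ordered by reverse inclusion. Let $(x_0,\dots,x_k)$ be a cluster point. Then $x_0=w$, and $(x_{i-1},x_i)\in Q$ for $i=1,\dots,k$.

Take $\eta$ from Lemma \ref{lem: S}(iii), and put $\alpha=\eta x_k\in S(x_k)$. We have $\eta x_0\in S(w)$, and $\eta x_i\in(\eta x_{i-1})\Delta$ by Remark \ref{rem: Delta}(i). By the choice of $w$, we get $\alpha\in S(w)$ as well. Lemma \ref{lem: thick} now gives
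$$\Theta\in w\alpha^{-1}p\quad\text{and}\quad\Theta\in x_k\alpha^{-1}p.$$
The map $x\mapsto x\alpha^{-1}p$ is continuous, so by the second condition there is $J$ for which $\Theta$ belongs to $q:=\sigma_Jw\alpha^{-1}p$. By the first condition, $\sigma_J\Theta\in q$. Since $q\in Y$, the set $\Theta\cap\sigma_J\Theta$ is wide, a contradiction.
\end{proof}

\section{Sparse sets and connected components}\label{section: groups}

Throughout this section, $G$ is a topological group definable in $M$, and the definable open subgroups $H$ form a basis of neighborhoods of the identity. Let $\mu$ be the intersection of all the groups $H^*$.

\subsection{Components and thick sets}

Recall that ${G^*}^{00}_M$ is the smallest $M$-type-definable subgroup of $G^*$ of bounded index, and ${G^*}^{000}_M$ is the smallest $M$-invariant one. By \cite[Subsection 2.2]{KP}, the definable topological components are the normal subgroups of $G^*$ given by
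$${G^*}^{00}_{\dt}=\mu\cdot{G^*}^{00}_M\quad\text{and}\quad{G^*}^{000}_{\dt}=\langle\mu^{G^*}\rangle\cdot{G^*}^{000}_M,$$
where $\langle\mu^{G^*}\rangle$ is the normal closure of $\mu$. So the second is contained in the first. For discrete $G$, the group $\mu$ is trivial.

For $B\supseteq M$, let $P_B$ be the set of all $g_0^{-1}g_1$, where $(g_i)_{i<\omega}$ is a $B$-indiscernible sequence in $G^*$. It is symmetric and contains the identity. For the following standard fact, see \cite[Sections 2 and 3]{Gi}.

\begin{fct}\label{fct: P}
i) Thick definable subsets of $G^*$ are closed under finite intersections. If $D$ is such a set, then for some $n$ it is \emph{$n$-thick}: for any $g_1,\dots,g_n\in G^*$ there are $i<j$ with $g_i^{-1}g_j\in D$.\\
ii) $P_B$ is the intersection of all thick $B$-definable subsets of $G^*$.\\
iii) $P_M$ generates ${G^*}^{000}_M$.
\end{fct}

\subsection{Equality of the components}

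We prove the following more precise form of Theorem \ref{thm: groups}.

\begin{thm}\label{thm: groups precise}
If $G^*$ is not a finite union of sparse sets, then
$${G^*}^{00}_{\dt}={G^*}^{000}_{\dt}=(\mu P_M\mu)^2.$$
\end{thm}

We will apply Theorem \ref{thm: stabilizer} to $\Gamma=G^*\rtimes\aut(\C/M)$, the group arising from the affine sort construction of \cite{GN}. Its elements are written as $g\tau$, with $\tau g\tau^{-1}=\tau(g)$. For a finite tuple $b$ and an $Mb$-definable basic subgroup $L$, put
$$\Lambda_{L,b}=L\cdot\aut(\C/Mb).$$
These subgroups form a downward directed family. Moreover, $\tau\Lambda_{L,b}\tau^{-1}=\Lambda_{\tau(L),\tau(b)}$, and $g\Lambda_{L,b}g^{-1}\supseteq\Lambda_{gLg^{-1},(b,g)}$. So they form a basis at the identity of a group topology on $\Gamma$.

Assume that $G^*$ is not a finite union of sparse sets, and fix a global type $r\in S_G(\C)$ which contains no sparse set. Let $\hat r$ be the family of those $A\in\cA(\Gamma)$ which contain all realizations in $G^*$ of $r|B$ for some small $B$. For any $A\in\cA(\Gamma)$, the set $A\cap G^*$ is invariant under $\aut(\C/Mb)$ for some finite $b$. It follows that $\hat r$ is an ultrafilter. Hence,
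$$\cI=\{A\in\cA(\Gamma):\gamma A\notin\hat r\text{ for all }\gamma\in\Gamma\}$$
is a proper, left-invariant ideal.

\begin{lem}\label{lem: group wide}
If $A$ is wide and $\Lambda_{L,b}A=A$, then $LP_{Mb}L\subseteq AA^{-1}$.
\end{lem}

\begin{proof}
Choose $h\tau\in\Gamma$ with $(h\tau)^{-1}A\in\hat r$. The family of sparse sets is invariant under $\aut(\C/M)$ and under left translations, so the global type $r'=h\cdot\tau(r)$ contains no sparse set. Since $h\tau g=h\tau(g)\tau$ for $g\in G^*$, there is a small $B\supseteq Mb$ such that $A\supseteq Z\tau$, where $Z$ is the set of realizations of $r'|B$. Then also $A\supseteq LZ\tau$.

For $D\in r'|B$, the $B$-definable set $LD$ belongs to $r'$, so it is not sparse. Thus, $LD(LD)^{-1}$ is thick and so contains $P_B$. By compactness,
$$P_B\subseteq LZ(LZ)^{-1}\subseteq AA^{-1}.$$
Every $Mb$-indiscernible sequence has an $\aut(\C/Mb)$-conjugate which is $B$-indiscernible. So every element of $P_{Mb}$ has an $\aut(\C/Mb)$-conjugate in $P_B$. The lemma follows, because $AA^{-1}$ is invariant under left and right multiplication by $\Lambda_{L,b}$.
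\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: groups precise}]
Put $P=\mu P_M\mu$. This set is symmetric and contains the identity. By Fact \ref{fct: P} and compactness, it is the intersection of the downward directed family of all sets $D=H^*D_0H^*$, where $H$ is a definable open subgroup of $G$, and $D_0$ is thick and $M$-definable.

Fix such a $D$, and fix $k\geq 1$. The set $\Theta=D\cdot\aut(\C/M)$ is invariant on both sides under $\Lambda_{H^*,\emptyset}$, so it belongs to $\cA(\Gamma)$. It is thick, since $D$ is thick and $M$-invariant and
$$(g\tau)^{-1}(g'\tau')=\tau^{-1}(g^{-1}g')\cdot\tau^{-1}\tau'.$$
Also, $\Theta\Theta^{-1}\cap G^*=DD^{-1}$. Take $A_1,\dots,A_n$ from Theorem \ref{thm: stabilizer}, and choose $L$ and $b$ with $\Lambda_{L,b}A_i=A_i$ for all $i$. Wide sets are non-empty, so Lemma \ref{lem: group wide} yields $(LP_{Mb}L)^k\subseteq DD^{-1}$. By compactness, there are $m<\omega$ and an $m$-thick definable set $D'$ with
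\begin{equation}\label{eq: transfer}
(LD'L)^k\subseteq DD^{-1}.
\end{equation}

As in \cite[Subsection 3.3]{KP}, we now move the parameters into $M$. Write $L=\bigcap_{i\leq l}g_iH_i^*g_i^{-1}$. Both \eqref{eq: transfer} and the $m$-thickness of $D'$ are first order conditions over $M$ on the $g_i$ and the parameters of $D'$. So they can be satisfied with all these parameters in $M$. For this new choice, $L\supseteq\mu$ and $D'\supseteq P_M$. Hence, $P^k\subseteq DD^{-1}$.

Intersecting over all $D$, we get $P^k\subseteq PP^{-1}=P^2$ for every $k$. So $P^2$ is an $M$-type-definable subgroup containing $\mu$. It has bounded index by Fact \ref{fct: P}(iii). Therefore,
$${G^*}^{00}_{\dt}\subseteq P^2\subseteq{G^*}^{000}_{\dt}\subseteq{G^*}^{00}_{\dt},$$
which completes the proof.
\end{proof}

We finish this section by checking the two cases mentioned in the introduction.

\begin{rem}
i) Suppose $G$ is definably topologically amenable. As explained in \cite[Subsection 3.3]{KP}, there is then a left-invariant, finitely additive probability measure on the algebra of definable subsets of $G$ which are left-invariant under some definable open subgroup. If $G^*$ were covered by $n$ sparse sets, then, as $M\prec\C$, the group $G$ would be covered by $n$ sets from this algebra, each with $n+1$ pairwise disjoint left translates. This is impossible. So Theorem \ref{thm: groups} implies \cite[Theorem 0.5]{KP}.\\
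ii) By compactness, a sparse set has pairwise disjoint sequences of translates of any small length. So a global type with bounded orbit under left translations contains no sparse set, and Theorem \ref{thm: groups} applies whenever such a type exists.
\end{rem}

\section{Extension bases and G-compactness}\label{section: main}

We now prove Theorem \ref{thm: main} and Corollary \ref{cor: amenable}. After naming the elements of $B$, we can assume that $B=\emptyset$.

\subsection{Preliminaries on Lascar distance}

The group $\autf_L(\C)$ is generated by the groups $\aut(\C/M)$ for small $M\prec\C$, and its orbits are the Lascar strong types. Kim-Pillay strong types are the classes of the finest bounded, $\emptyset$-type-definable equivalence relation. They are unions of Lascar strong types.

Write $a\sim b$ if $(a,b)$ starts an infinite indiscernible sequence. A formula $\theta(x,y)$ without parameters, with $x$ and $y$ of the same sorts, is \emph{thick} if for every sequence $(a_i)_{i<\omega}$ there are $i<j$ with $\models\theta(a_i,a_j)$. The following is standard; see \cite{CLPZ} or \cite[Chapter 9]{Ca}.

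\begin{fct}\label{fct: Lascar}
i) Thick formulas are closed under conjunction, and $a\sim b$ if and only if $\models\theta(a,b)$ for all thick $\theta$. The relation $\sim$ is symmetric.\\
ii) If $a\equiv_Mb$ for a model $M$, then $a\sim c\sim b$ for some $c$. If $a\sim b$, then $a\equiv_Mb$ for some model $M$.
\end{fct}

We use only two properties of forking, both valid in every theory. A partial type over a set $F$ which does not fork over $\emptyset$ extends to a complete type over $F$ which does not fork over $\emptyset$. If $\tp(e/m)$ does not fork over $\emptyset$ and $(m_j)_{j<\omega}$ is an indiscernible sequence of realizations of $\tp(m)$, then there is $e'$ with $e'm_j\equiv em$ for all $j$.

\subsection{The forking ideal on the automorphism group}

Let $\Gamma=\aut(\C)$, with the pointwise convergence topology. For a finite tuple $m$, write $\Gamma_m=\aut(\C/m)$.

\begin{dfn}
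A set $A\in\cA(\Gamma)$ \emph{divides} if there are a finite tuple $m$ and $f_j\in\Gamma$, $j<\omega$, such that $\Gamma_mA=A$, the sequence $(f_j(m))_{j<\omega}$ is indiscernible, and $\bigcap_{j<\omega}f_jA=\emptyset$. Let $\cI$ be the ideal of $\cA(\Gamma)$ generated by the sets which divide.
\end{dfn}

If $m$ and $(f_j)$ witness that $A$ divides, then $g(m)$ and $(f_jg^{-1})$ witness that $gA$ divides. So $\cI$ is left-invariant.

\begin{lem}\label{lem: proper}
If $\emptyset$ is an extension base, then $\cI$ is proper.
\end{lem}

\begin{proof}
Suppose $\Gamma=A_1\cup\dots\cup A_n$, where each $A_i$ divides, with a witnessing tuple $m_i$. Choose a finite tuple $e$ such that $A_i\Gamma_e=A_i$ for all $i$. Since $\tp(e)$ does not fork over $\emptyset$, there is $g\in\Gamma$ such that $\tp(g(e)/m_1\dots m_n)$ does not fork over $\emptyset$. Take $i$ with $g\in A_i$, and let $(f_j)$ witness, together with $m_i$, that $A_i$ divides.

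There is $h\in\Gamma$ such that $(h(e),f_j(m_i))\equiv(g(e),m_i)$ for all $j$. Then $f_j^{-1}h(e)\equiv_{m_i}g(e)$, so
$$f_j^{-1}h\in\Gamma_{m_i}\,g\,\Gamma_e\subseteq A_i.$$
Thus, $h\in\bigcap_jf_jA_i$, a contradiction.
\end{proof}

\begin{lem}\label{lem: forking}
If a formula $\varphi(y)$ with parameters forks over $\emptyset$, then for any tuple $a$ of the sorts of $y$, the set $\{g\in\Gamma:\ \models\varphi(g(a))\}$ belongs to $\cI$.
\end{lem}

\begin{proof}
Sets of this form belong to $\cA(\Gamma)$, as a formula involves finitely many variables and parameters. So it is enough to consider a dividing formula $\psi(y,m)$. Let $A$ be the corresponding set, and let $(f_j(m))_{j<\omega}$ be an indiscernible sequence witnessing dividing. Since $f_jA=\{g:\ \models\psi(g(a),f_j(m))\}$, we get $\bigcap_jf_jA=\emptyset$.
\end{proof}

\begin{lem}\label{lem: models}
Let $A_1,\dots,A_n$ be wide, and put $J=\bigcap_iA_iA_i^{-1}$. Then $\aut(\C/M)\subseteq J^2$ for every model $M$.
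\end{lem}

\begin{proof}
Choose a finite $m$ with $\Gamma_mA_i=A_i$ for all $i$. We first note that $m\sim f(m)$ implies $f\in J$. Indeed, there is an indiscernible sequence $(f_j(m))_{j<\omega}$ with $f_0=\mathrm{id}$ and $f_1=f$. Since $A_i$ does not divide, $A_i\cap fA_i\neq\emptyset$.

Now, let $\tau\in\aut(\C/M)$. By Fact \ref{fct: Lascar}(ii), there is $f\in\Gamma$ with $m\sim f(m)\sim\tau(m)$. Then also $m\sim f^{-1}\tau(m)$. So both $f$ and $f^{-1}\tau$ belong to $J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Write $b=\sigma(a)$, where $\sigma$ is a product of $l\geq 1$ automorphisms, each fixing some model pointwise. Let $\theta(x,y)$ be a thick formula, with $x$ and $y$ of the sorts of $a$. Put
$$\Theta=\{g\in\Gamma:\ \models\theta(a,g(a))\}\in\cA(\Gamma).$$
We have $g^{-1}h\in\Theta$ if and only if $\models\theta(g(a),h(a))$, so $\Theta$ is thick. By Lemma \ref{lem: proper}, we can apply Theorem \ref{thm: stabilizer} to $\cI$, $\Theta$ and $k=2l$. By Lemma \ref{lem: models}, the wide sets $A_i$ which it provides satisfy $\sigma\in(\bigcap_iA_iA_i^{-1})^{k}$. Therefore,
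$$\Theta\cap\sigma\Theta=\{g\in\Gamma:\ \models\theta(a,g(a))\wedge\theta(b,g(a))\}$$
is wide. By Lemma \ref{lem: forking}, the formula $\theta(a,y)\wedge\theta(b,y)$ does not fork over $\emptyset$.

As thick formulas are closed under conjunction, the partial type
$$\{\theta(a,y)\wedge\theta(b,y):\theta\text{ is thick}\}$$
does not fork over $\emptyset$. Let $c$ realize a completion of it over $ab$ which does not fork over $\emptyset$. By Fact \ref{fct: Lascar}(i), $a\sim c$ and $b\sim c$.

So equality of Lascar strong types is defined by $(\exists z)(x\sim z\wedge y\sim z)$. Thus, this bounded equivalence relation is $\emptyset$-type-definable, and its classes are the Kim-Pillay strong types.
\end{proof}

The next example shows that the bound is attained. It is a bipartite version of the familiar double cover of the random graph.

\begin{ex}\label{ex: sharp}
Consider finite structures with two sorts $S_0$ and $S_1$, a fixed-point-free involution $s$ of $S_0$, and a relation $R\subseteq S_1\times S_0$ satisfying $R(y,x)\leftrightarrow\neg R(y,s(x))$. They form a Fra\"iss\'e class. The theory $T_0$ of its limit is $\omega$-categorical and has quantifier elimination.

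$T_0$ is amenable. Indeed, consider the type of a tuple enumerating a substructure. Extend it to a random global type as follows. Declare all coordinates to lie outside $\C$. For each pair consisting of an element $y$ of sort $S_1$ and an $s$-orbit, one coming from the tuple and the other from $\C$, toss an independent fair coin to decide which point of the orbit is $R$-related to $y$. The resulting Keisler measure is $\aut(\C)$-invariant.

Let $a\in S_0$. Any sequence of elements from distinct $s$-orbits is indiscernible, so $a\sim c\sim s(a)$ for all $c\in S_0\setminus\{a,s(a)\}$. On the other hand, every model contains an element of $S_1$, over which $a$ and $s(a)$ have different types. So $d_\emptyset(a,s(a))=d'_\emptyset(a,s(a))=2$.
\end{ex}

\begin{proof}[Proof of Corollary \ref{cor: amenable}]
The theory of a countable, $\omega$-categorical structure with amenable automorphism group is amenable by \cite{HKP2}. Let $T$ be any amenable theory. A formula dividing over $\emptyset$ has an infinite sequence of conjugates which is $k$-inconsistent for some $k$, so it is null for every $\aut(\C)$-invariant Keisler measure. The same then holds for forking formulas. Hence, $\emptyset$ is an extension base, and Theorem \ref{thm: main} applies. Optimality follows from Example \ref{ex: sharp}.
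\end{proof}

\subsection{Comments and questions}

Being an extension base is not necessary for G-compactness: the dense circular order is G-compact, although $x=x$ forks over $\emptyset$ there. It is necessary for the full conclusion of Theorem \ref{thm: main}, as one sees by taking $a=b$.

In Lemma \ref{lem: proper} we have no control over the tuple $e$. So our proof uses non-forking of all types over $B$, even to treat a single Lascar strong type. In NIP theories the following question has a positive answer \cite{HP}.

\begin{ques}
Assume only that $\tp(a/B)$ does not fork over $B$. Must the Lascar and Kim-Pillay strong types of $a$ over $B$ coincide?
\end{ques}

Finally, Theorem \ref{thm: groups} keeps the assumption from \cite{KP} that the topology is given by open subgroups. For amenable groups this assumption was removed in \cite{HKP1}, and our results do not include that case.

\begin{ques}
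Is there a version of Theorem \ref{thm: groups} for arbitrary topological groups?
\end{ques}

\begin{thebibliography}{99}

\bibitem{Au} J. Auslander, \emph{Minimal flows and their extensions}, North-Holland Mathematics Studies 153, North-Holland, 1988.

\bibitem{Au2} J. Auslander, \emph{A group theoretic condition in topological dynamics}, Topology Proc. 28 (2004).

\bibitem{BC} I. Ben Yaacov, A. Chernikov, \emph{An independence theorem for $\mathrm{NTP}_2$ theories}, J. Symb. Log. 79 (2014).

\bibitem{Ca} E. Casanovas, \emph{Simple theories and hyperimaginaries}, Lecture Notes in Logic 39, Cambridge University Press, 2011.

\bibitem{CLPZ} E. Casanovas, D. Lascar, A. Pillay, M. Ziegler, \emph{Galois groups of first order theories}, J. Math. Log. 1 (2001).

\bibitem{Ch} A. Chernikov, \emph{A counterexample to Petrykowski's conjecture}, arXiv:2609.05711.

\bibitem{CHK} A. Chernikov, E. Hrushovski, A. Kruckman, K. Krupi\'nski, S. Moconja, A. Pillay, N. Ramsey, \emph{Invariant measures in simple and in small theories}, J. Math. Log. 23 (2023), 2250025.

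\bibitem{DKR} J. Dobrowolski, B. Kim, N. Ramsey, \emph{Independence over arbitrary sets in $\mathrm{NSOP}_1$ theories}, Ann. Pure Appl. Logic 173 (2022); arXiv:1909.08368.

\bibitem{Gi} J. Gismatullin, \emph{Model theoretic connected components of groups}, Israel J. Math. 184 (2011).

\bibitem{GN} J. Gismatullin, L. Newelski, \emph{G-compactness and groups}, Arch. Math. Logic 47 (2008), 479--501.

\bibitem{Gl} S. Glasner, \emph{Proximal flows}, Lecture Notes in Mathematics 517, Springer, 1976.

\bibitem{HK} B. Host, B. Kra, \emph{Nil-Bohr sets of integers}, Ergodic Theory Dynam. Systems 31 (2011).

\bibitem{Hr} E. Hrushovski, \emph{Stable group theory and approximate subgroups}, J. Amer. Math. Soc. 25 (2012), 189--243.

\bibitem{HKP1} E. Hrushovski, K. Krupi\'nski, A. Pillay, \emph{Amenability, connected components, and definable actions}, Selecta Math. (N.S.) 28 (2022).

\bibitem{HKP2} E. Hrushovski, K. Krupi\'nski, A. Pillay, \emph{On first order amenability}, arXiv:2004.08306.

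\bibitem{HP} E. Hrushovski, A. Pillay, \emph{On NIP and invariant measures}, J. Eur. Math. Soc. 13 (2011).

\bibitem{Ki} B. Kim, \emph{A note on Lascar strong types in simple theories}, J. Symb. Log. 63 (1998).

\bibitem{KP17} K. Krupi\'nski, A. Pillay, \emph{Generalised Bohr compactification and model-theoretic connected components}, Math. Proc. Cambridge Philos. Soc. 163 (2017), 219--249.

\bibitem{KP} K. Krupi\'nski, A. Pillay, \emph{Amenability, definable groups, and automorphism groups}, Adv. Math. 345 (2019), 1253--1299.

\bibitem{KPR} K. Krupi\'nski, A. Pillay, T. Rzepecki, \emph{Topological dynamics and the complexity of strong types}, Israel J. Math. 228 (2018).

\bibitem{MW} J.-C. Massicot, F. O. Wagner, \emph{Approximate subgroups}, J. \'Ec. polytech. Math. 2 (2015).

\bibitem{MOS} S. Montenegro, A. Onshuus, P. Simon, \emph{Stabilizers, groups with f-generics in $\mathrm{NTP}_2$ and PRC fields}, arXiv:1610.03150.

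\bibitem{Ne} L. Newelski, \emph{Topological dynamics of definable group actions}, J. Symb. Log. 74 (2009).

\bibitem{Sa} T. Sanders, \emph{On a nonabelian Balog--Szemer\'edi-type lemma}, J. Aust. Math. Soc. 89 (2010).

\bibitem{Si} P. Simon, \emph{On amalgamation in $\mathrm{NTP}_2$ theories and generically simple generics}, Notre Dame J. Form. Log. 61 (2020).

\end{thebibliography}

\end{document}
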